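\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\renewcommand{\labelenumi}{(\alph{enumi})}
\newtheorem{thmint}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}

\begin{document}

\title[Varieties over quasi-finite fields]{On rationally connected varieties over quasi-finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

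\begin{abstract}
Ax showed that a quasi-finite field need not be $C_1$. The conjecture
of Kato and Kuzumaki predicts that a hypersurface of degree $d\leq n$
in $\bbP^n$ over such a field still has a zero-cycle of degree $1$.
We prove this for every quasi-finite field whose canonical Henselian
valuation has residue characteristic $0$, and we prove it there for
all smooth projective rationally connected varieties as well. For
hypersurfaces we also treat all residue characteristics that are large
with respect to $d$, and all quasi-finite algebraic extensions of
$\bbQ$.

The main step is valid in every characteristic: if the absolute Galois
group of a perfect field is $\bbZ_p$, then either the field is
Henselian, or every smooth projective separably rationally connected
variety over it has a rational point.
\end{abstract}
\maketitle

\section{Introduction and Results}
Over a finite field, hypersurfaces of small degree and rationally
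connected varieties have rational points. We ask how much of this is
forced by the absolute Galois group alone. We first recall the history
of the question, and then state the results and describe the proof.

\subsection{Fields of Dimension One}
A field $K$ is $C_1$ if every hypersurface of degree $d\leq n$ in
$\bbP^n_K$ has a rational point. Such a field has dimension at most
$1$, that is, the Brauer groups of its finite extensions vanish. Serre
asked about the converse, see \cite{Serre}, II.3. It fails even for
\textbf{quasi-finite} fields, i.e.\ perfect fields with absolute
Galois group $\hat\bbZ$:

\begin{thmint}[Ax \cite{Ax65}]\label{thm:Ax}
There exists a quasi-finite field which is not $C_1$.
\end{thmint}

The hypersurfaces of Ax have closed points of coprime degrees. Kato
and Kuzumaki \cite{KK} call a field $C_1^0$ if, over each of its finite
extensions, every hypersurface of degree $d\leq n$ in $\bbP^n$ has a
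zero-cycle of degree $1$. The first case of their conjecture says that
fields of dimension at most $1$ are $C_1^0$. Colliot-Th\'el\`ene and
Madore \cite{CTM} disproved this by means of a cubic surface. Their
field is obtained by repeatedly passing to function fields, a process
which gives no bound on the Galois group. So their example leaves open
the case of quasi-finite fields. (For other cases of the conjecture
see \cite{Wittenberg,Izquierdo}.)

Positive results are known for particular quasi-finite fields, each
time because of a special feature of the field. For finite fields one
counts points, as in the theorems of Chevalley--Warning and Esnault
\cite{Esnault}. For $\mathbb{C}((t))$ one has the theorems of Lang
\cite{Lang} and Graber--Harris--Starr \cite{GHS}. For pseudo
algebraically closed (PAC) fields one finds a geometrically irreducible
subvariety, see Ax \cite{Ax68} and Koll\'ar \cite{Kollar07}.

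\subsection{Zero-Cycles over Quasi-Finite Fields}
We call a field $K$ \textbf{procyclic} if it is perfect, it is not
real closed, and its absolute Galois group $\gal(K)$ is procyclic.
Quasi-finite fields are procyclic. We call $K$ \textbf{Henselian} if it
admits a nontrivial Henselian valuation. By the \textbf{residue
characteristic} of $K$ we mean that of its canonical Henselian
valuation (Section~\ref{sec:valuations}). If $K$ is not Henselian, this
is just the characteristic of $K$. Fields of iterated Puiseux series
over $\mathbb{C}$, like those of Ax, have residue characteristic $0$.

The first result settles the question in residue characteristic $0$,
and not only for hypersurfaces.

\begin{thmint}\label{thm:main}
Let $K$ be a procyclic field of residue characteristic $0$. Then $K$
is $C_1^0$, and every smooth projective rationally connected variety
over $K$ has a zero-cycle of degree $1$.
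\end{thmint}

As in the theorem of Ax and Kochen \cite{AxKochen}, this extends to
large residue characteristics.

\begin{thmint}\label{thm:large}
For every $d$ there is an integer $\ell(d)$ with the following
property. Over a procyclic field of residue characteristic larger than
$\ell(d)$, every hypersurface of degree $d\leq n$ in $\bbP^n$ has a
zero-cycle of degree $1$.
\end{thmint}

For almost all $\sigma\in\gal(\bbQ)$, in the sense of the Haar
measure, the fixed field $\tilde\bbQ(\sigma)$ is PAC, and hence $C_1$
(\cite{FJ}, Theorem~18.6.1, and \cite{Ax68}). For zero-cycles we
remove the exceptional set, except for the complex conjugations.

\begin{thmint}\label{thm:algebraic}
The field $\tilde\bbQ(\sigma)$ is $C_1^0$ for every
$\sigma\in\gal(\bbQ)$ which is not of order $2$.
\end{thmint}

\subsection{Rational Points}
Let $p$ be a prime. A \textbf{$\bbZ_p$-field} is a perfect field whose
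absolute Galois group is isomorphic to $\bbZ_p$. The theorems above
follow from results on rational points over $\bbZ_p$-fields. The
central one has no restriction on the characteristic.

\begin{thmint}\label{thm:key}
Let $K$ be a $\bbZ_p$-field and $X$ a smooth projective separably
rationally connected variety over $K$. If $X(K)=\emptyset$, then $K$
is Henselian.
\end{thmint}

Combined with a study of the Henselian case, it gives a positive
answer to Serre's question for the following fields.

\begin{thmint}\label{thm:points}
Let $K$ be a $\bbZ_p$-field.
\begin{enumerate}
\item If the residue characteristic of $K$ is $0$, then $K$ is $C_1$
and every smooth projective rationally connected variety over $K$ has
a rational point.
\item If $K$ is algebraic over $\bbQ$, then $K$ is $C_1$.
\end{enumerate}
\end{thmint}

One cannot replace $\bbZ_p$ in (a) by $\hat\bbZ$, by the examples of
Ax.

\subsection{Bounded Functions}
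A real conic without points and the boundedness of $1/(1+x^2)$ are two
signs of the ordering of $\mathbb{R}$. The proof of
Theorem~\ref{thm:key} derives a statement of the second kind from one
of the first kind.

Suppose that $X$ has no point over $K$, but has one over the extension
of degree $p$. We find a polynomial $q$ such that $1/q(x)$ is bounded
on $K$ in the \'etale-open topology of Johnson, Tran, Walsberg, and Ye
\cite{JTWY}. To do so, we cover the complement of a neighborhood of
$0$ by the rational points of a twisted finite cover which has no
rational point over $0$. We pull the cover back along
$x\mapsto\varepsilon/q(x)$. For $\varepsilon=0$ the resulting curve
degenerates to a comb, and the comb maps to $X$. The map deforms, so
for small $\varepsilon$ the curve has no rational point. Finally we
show that the values of $1/q$ lie in a proper valuation ring of an
elementary extension of $K$.

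The smoothing of combs is due to Koll\'ar, Miyaoka, and Mori
\cite{KMM}, and its use over ample fields with conjugate teeth is due
to Koll\'ar \cite{Kollar99}. The description of neighborhoods by finite
covers is a form of \cite{JTWY2}, Theorem~C(2). Rings generated by the
values of $1/q$ were studied by Roquette \cite{Roquette}.

\subsection{What Remains Open}
We do not prove the conjecture of Kato and Kuzumaki for all
quasi-finite fields. For each degree $d$, finitely many positive
residue characteristics are left, unless the field is algebraic over
$\bbQ$. The reason is that we pass from Theorem~\ref{thm:key} to
singular hypersurfaces and to Henselian fields by a theorem of Hogadi
and Xu, by resolution of singularities, and by the Ax--Kochen--Ershov
principle. All three are used in characteristic $0$.

\section{Preliminaries}
This section fixes the notation and states the known results that we
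use. The algebraic closure of $K$ is denoted by $\tilde K$.

\subsection{$\bbZ_p$-Fields}
A perfect field is a $\bbZ_p$-field if and only if it has exactly one
extension of degree $n$ when $n$ is a power of $p$, and none otherwise.
Hence the $\bbZ_p$-fields form an elementary class. Finite extensions
of $\bbZ_p$-fields are $\bbZ_p$-fields. A $\bbZ_p$-field is not formally
real, since $\bbZ_p$ has no involution.

\begin{lemma}\label{lem:Zp}
Let $K$ be a $\bbZ_p$-field and $L$ its extension of degree $p$.
\begin{enumerate}
\item Every finite $K$-scheme without a $K$-point admits a
$K$-morphism to $\Spec L$.
\item Every monic polynomial in $K[Z]$ without a root in $K$ is the
norm $N_{L/K}(g)$ of a monic $g\in L[Z]$.
\item $K$ is \textbf{ample}: a smooth curve with a $K$-point has
infinitely many.
\end{enumerate}
\end{lemma}

\begin{proof}
Every proper finite extension of $K$ contains $L$. Together with
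Hensel's lemma this gives (a). If $\theta\in\tilde K\smallsetminus K$,
then $L\subseteq K(\theta)$, so the minimal polynomial of $\theta$ over
$K$ is the norm of the one over $L$. This gives (b). Assertion (c)
holds for all fields with a pro-$p$ absolute Galois group
\cite{CT00,Jarden}.
\end{proof}

\subsection{Henselian Valuations}\label{sec:valuations}
The \textbf{canonical Henselian valuation} $v_K$ of a field $K$ is
defined as follows (\cite{EP}, Section~4.4). If some Henselian
valuation of $K$ has a separably closed residue field, then $v_K$ is
the coarsest such valuation. Otherwise $v_K$ is the finest Henselian
valuation of $K$. If $K$ is not separably closed, then $K$ is Henselian
if and only if $v_K$ is nontrivial.

\begin{fact}[{\cite{EP}, Theorem~4.4.3}]\label{fact:down}
Let $N/K$ be a Galois extension such that $N$ is not separably closed.
Then the restriction of $v_N$ to $K$ is Henselian. In particular, if
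$N$ is Henselian, then so is $K$.
\end{fact}

\begin{corollary}\label{cor:reschar}
In Fact~\ref{fact:down}, the residue characteristic of $N$ is either
$0$ or equal to that of $K$.
\end{corollary}

\begin{proof}
It suffices to show that $v_N|_K$ is a coarsening of $v_K$. This is
clear if $v_K$ is the finest Henselian valuation. Otherwise the
extension of $v_K$ to $N$ has a separably closed residue field, so
$v_N$ is a coarsening of it.
\end{proof}

Jahnke and Koenigsmann \cite{JK} give one parameter-free formula in
the language of rings which defines the canonical $p$-Henselian
valuation in all fields that have characteristic $p$ or contain a
primitive $p$th root of unity, except when $p=2$ and the residue field
is Euclidean. On a $\bbZ_p$-field this valuation is $v_K$. The
hypothesis on roots of unity holds, and the exception does not occur,
since the field is not formally real. Thus we have

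\begin{fact}[Jahnke--Koenigsmann]\label{fact:definable}
One parameter-free formula defines the valuation ring of $v_K$ in all
$\bbZ_p$-fields $K$.
\end{fact}

\begin{lemma}\label{lem:unramified}
Let $v$ be a Henselian valuation of a $\bbZ_p$-field $K$ whose residue
field $k$ is not separably closed. Then $\tilde K/K$ is unramified, the
value group is divisible, and $k$ is a $\bbZ_p$-field.
\end{lemma}

\begin{proof}
The group $\gal(k)$ is a nontrivial quotient of $\bbZ_p$. If it were
finite, $k$ would be real closed and $K$ would be formally real. Hence
$\gal(K)\to\gal(k)$ is an isomorphism and the inertia group is trivial.
So $\tilde K$ has the same value group as $K$, and its residue field is
separable over $k$.
\end{proof}

We also use the Ax--Kochen--Ershov principle: two Henselian valued
fields with residue fields of characteristic $0$ are elementarily
equivalent if their residue fields and their value groups are.

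\subsection{Rationally Connected Varieties}
Let $X$ be a smooth projective geometrically integral variety over
$K$. A morphism $\varphi\colon\bbP^1\to X$ is \textbf{very free} if
$\varphi^*T_X\cong\bigoplus_i\calO(a_i)$ with all $a_i\geq1$. We call
$X$ \textbf{separably rationally connected} if such a morphism exists
over $\tilde K$. In characteristic $0$ this is the same as being
rationally connected. It is an open condition in smooth projective
families (\cite{KollarBook}, Theorem~IV.3.11).

\begin{fact}[{\cite{KollarBook}, Theorem~IV.3.9}]\label{fact:curve}
If $X$ is separably rationally connected, then every finite subset of
$X(\tilde K)$ lies in the image of a very free morphism defined over
$\tilde K$.
\end{fact}

\begin{fact}[Hogadi--Xu {\cite{HX}, Theorem~1.2}]\label{fact:HX}
Let $k$ be a field of characteristic $0$, let $B$ be a smooth curve
over $k$, and let $c\in B(k)$. Let $\calX\to B$ be a projective
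morphism of $k$-varieties whose geometric generic fiber is rationally
connected. Then the fiber over $c$ contains a geometrically irreducible
rationally connected closed $k$-subvariety.
\end{fact}

\section{Neighborhoods and Twisted Covers}
Throughout this section $K$ is a $\bbZ_p$-field and $L$ is its
extension of degree $p$. We compare two ways of saying that a point of
$K^m$ is close to the origin: that it lifts to an \'etale cover, and
that it does not lift to a finite cover.

\begin{definition}
A subset of $K^m$ is a \textbf{neighborhood of $0$} if it contains the
image of $E(K)$ for some \'etale morphism $E\to\bbA^m_K$ which has a
$K$-point over $0$.
\end{definition}

Fiber products show that the intersection of two neighborhoods is a
neighborhood. By Lemma~\ref{lem:Zp}(c), every neighborhood of $0$ in
$K$ is infinite.

The next proposition is essentially \cite{JTWY2}, Theorem~C(2). We
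need it for a single polynomial, so we give a proof. It is an instance
of the twisting method, in which a prescribed splitting of a fiber is
expressed by a rational point on an auxiliary cover, cf.\ \cite{Debes}
and \cite{BS}, Proposition~3.2.

\begin{proposition}\label{prop:twist}
Let $U$ be a neighborhood of $0$ in $K^m$. Then there is a polynomial
$\gamma(b,Z)\in K[b_1,\ldots,b_m,Z]$, monic of positive degree in $Z$,
such that
\begin{enumerate}
\item $\gamma(0,Z)$ has no root in $K$;
\item if $b\in K^m$ and $\gamma(b,Z)$ has no root in $K$, then
$b\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $U$ is the image of the $K$-points of a standard
\'etale scheme
\[
\Spec\,\bigl(R[Z]/(g)\bigr)[1/s],\qquad R=K[b_1,\ldots,b_m][1/\delta].
\]
Here $\delta(0)\neq0$, the polynomial $g\in R[Z]$ is monic of degree
$n$, and $g(0,Z)$ has a simple root $z_0\in K$ with $s(0,z_0)\neq0$.

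For $0\leq r\leq n$ with $p\mid n-r$, let $W_r$ be the $R$-scheme of
tuples $(z_1,\ldots,z_r,g_1)$, where $g_1$ lies in the Weil restriction
from $L$ to $K$ of the space of monic polynomials of degree $(n-r)/p$,
and
\[
g(b,Z)=N_{L/K}(g_1)\prod_{i=1}^r(Z-z_i),\qquad
s(b,z_1)=\cdots=s(b,z_r)=0.
\]
After base change to $L$, its coordinate ring is generated by
coefficients of monic factors of $g$. So $W_r$ is finite over $R$. Let
$W=\Spec A$ be the disjoint union of the $W_r$.

Suppose that $b\in K^m\smallsetminus U$ and $\delta(b)\neq0$. Then
$s(b,Z)$ vanishes at every root of $g(b,Z)$ in $K$. By
Lemma~\ref{lem:Zp}(b), $b$ lifts to $W(K)$. On the other hand, $0$
does not lift to $W(K)$. Indeed, $z_0$ cannot be one of the $z_i$,
since $s(0,z_0)\neq0$. Nor can it be a root of $N_{L/K}(g_1)$, since it
would then be a root of all $p$ conjugates of $g_1$.

Let $A_0$ be the coordinate ring of the fiber of $W$ over $0$. By
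Lemma~\ref{lem:Zp}(a) it is an $L$-algebra. Choose
$\theta\in L\smallsetminus K$ and lift its image in $A_0$ to
$\beta\in A$. By Nakayama's lemma, after replacing $\delta$ by a
multiple which does not vanish at $0$, the $R$-module $A$ is generated
by lifts of a $K$-basis of $A_0$. Represent multiplication by $\beta$
on these generators by a matrix over $R$, and let $\gamma_1\in R[Z]$ be
its characteristic polynomial. Then $\gamma_1(\beta)=0$, so
$\gamma_1(b,Z)$ has a root in $K$ whenever $b$ lifts to $W(K)$. Also
$\gamma_1(0,Z)$ is a power of the minimal polynomial of $\theta$.

For large $N$ the expression
\[
\gamma(b,Z)=\delta(b)^{N\deg\gamma_1}\,
\gamma_1\bigl(b,Z/\delta(b)^N\bigr)\cdot
N_{L/K}\bigl(Z-\theta\delta(b)\bigr)
\]
is a polynomial. It is monic in $Z$ and satisfies (a). If
$\gamma(b,Z)$ has no root in $K$, then the last factor shows that
$\delta(b)\neq0$, and the first shows that $b$ does not lift to $W(K)$.
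Hence $b\in U$.
\end{proof}

\section{Bounded Functions}\label{sec:bounded}
In this section $K$ is a $\bbZ_p$-field, $L$ is its extension of degree
$p$, and $X$ is a smooth projective separably rationally connected
variety over $K$ with
\[
X(K)=\emptyset\qquad\text{and}\qquad X(L)\neq\emptyset.
\]
We attach a polynomial $q$ to $X$, show that certain curves built from
$q$ map to $X$, and deduce that $1/q$ is bounded.

\subsection{The Polynomial $q$}
Fix $P\in X(L)$ and let $P_1,\ldots,P_p$ be its conjugates. By
Fact~\ref{fact:curve} there are a finite extension $M/L$, a very free
morphism $\varphi\colon\bbP^1_M\to X_M$, and points
$c_1,\ldots,c_p\in\bbA^1(M)$ with $\varphi(c_i)=P_i$. Let $q\in K[x]$
be a monic irreducible polynomial with $K[x]/(q)\cong M$. It has no root
in $K$. It is essential that this one polynomial serves for all the
covers considered below.

\subsection{Maps from Covers to $X$}

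\begin{proposition}\label{prop:comb}
Let $1\leq j\leq m$, and let $\gamma(b,T,Z)\in K[b_1,\ldots,b_m,T,Z]$
be monic of positive degree in $Z$. Assume that $\gamma(0,0,Z)$ has no
root in $K$. Then there is a neighborhood $V$ of $0$ in $K^m$ such that
\[
\gamma\bigl(b,\,b_j/q(x),\,Z\bigr)
\]
has no root in $K$ for all $b\in V$ and all $x\in K$.
\end{proposition}

\begin{proof}
Put $S=\bbA^m_K$. The proof has three steps.

\textbf{Step A.} \textit{A family of curves.}
Let $n=\deg_Z\gamma$, and choose $w$ such that the coefficient of
$Z^{n-i}$ in $\gamma$ has degree at most $iw$ in $T$ for each $i$. Then
$\gamma=0$ extends to a closed subscheme $\calY$ of the total space of
$\calO(w)$ which is finite and flat over $S\times\bbP^1_T$. Let $Y$ be
the fiber of $\calY$ over $b=0$, and let
\[
F=\Spec K[Z]/(\gamma(0,0,Z))
\]
be the fiber of $Y$ over $T=0$. These schemes need not be reduced.

Write $T=T_1/T_0$ and $x=x_1/x_0$, and let $Q(x_0,x_1)$ be the
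homogenization of $q$. Define
$\Gamma\subseteq S\times\bbP^1_x\times\bbP^1_T$ by
\[
T_1\,Q(x_0,x_1)=b_j\,T_0\,x_0^{\deg q}.
\]
This equation is nonzero on every fiber, so $\Gamma$ is flat over $S$.
Hence
\[
C=\Gamma\times_{S\times\bbP^1_T}\calY
\]
is flat and projective over $S$.

The fiber $\Gamma_0$ is the comb $T_1Q=0$. Its handle is
$\{T_1=0\}\cong\bbP^1_K$, and its teeth form the scheme
$\{Q=0\}\cong\bbP^1_M$. Their preimages in $C_0$ are
\[
H=\bbP^1_K\times_KF\qquad\text{and}\qquad D=Y_M,
\qquad\text{with}\qquad H\cap D=F_M.
\]
Denote by $\calO_D(1)$ the pullback of $\calO(1)$ from $\bbP^1_T$. It is
ample. Since $C_0\to\Gamma_0$ is flat, the usual sequences on the comb
pull back to exact sequences
\begin{gather}
0\to\calO_{C_0}\to\calO_H\oplus\calO_D\to\calO_{F_M}\to0,
\label{eq:glue}\\
0\to\calO_D(-1)\to\calO_{C_0}\to\calO_H\to0.\label{eq:filter}
\end{gather}

\textbf{Step B.} \textit{There is a $K$-morphism $f\colon C_0\to X$
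with $H^1(C_0,f^*T_X)=0$.}
As $F(K)=\emptyset$, Lemma~\ref{lem:Zp}(a) gives a morphism
$F\to\Spec L$. Let $f_F\colon F\to X$ be its composition with $P$. Over
$M$ this map is locally constant, with values among the points
$P_i=\varphi(c_i)$. So its base change to $M$ equals $\varphi\circ c$
for a regular function $c$ on $F_M$.

Choose $N\geq1$ such that $H^1(D,\calO_D(r))=0$ for all $r\geq N-2$.
Then we may prescribe a section $s$ of $\calO_D(N)$ on the divisor
$T_0T_1=0$. Take $s=cT_0^N$ on the fiber $T=0$, which is $F_M$, and
$s=T_1^N$ on the fiber $T=\infty$. The sections $T_0^N$ and $s$ have no
common zero. Thus $s/T_0^N$ is a morphism
\[
u\colon D\to\bbP^1_M\qquad\text{with}\qquad
u^*\calO(1)=\calO_D(N),\quad u|_{F_M}=c.
\]
Define $f$ on $H$ as the projection to $F$ followed by $f_F$, and on $D$
as $\varphi\circ u$ followed by $X_M\to X$. The two maps agree on
$F_M$, so they glue by \eqref{eq:glue}.

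On $H$ the bundle $f^*T_X$ is pulled back from the finite scheme $F$,
so $H^1(H,f^*T_X)=0$. If $\varphi^*T_X=\bigoplus_i\calO(a_i)$, then
\[
H^1\bigl(D,f^*T_X(-1)\bigr)=\bigoplus_iH^1\bigl(D,\calO_D(a_iN-1)\bigr)=0,
\]
because $a_i\geq1$. Now \eqref{eq:filter} gives $H^1(C_0,f^*T_X)=0$.

\textbf{Step C.} \textit{Deformation.}
Since $X$ is smooth and $C/S$ is flat and projective, the obstructions
to deforming $f$ vanish by Step~B. That is, the morphism
$\Hom_S(C,X\times S)\to S$ is smooth at the $K$-point $[f]$
(\cite{KollarBook}, Theorem~II.1.7; note that $C_0$ has no embedded
points, being finite and flat over a reduced curve). So it has a
section over an \'etale $S$-scheme $E$ with a $K$-point over $0$. Let
$V$ be the image of $E(K)$.

For $b\in V$ there is a $K$-morphism $C_b\to X$, and therefore
$C_b(K)=\emptyset$. For $x\in K$ the pair $(x,b_j/q(x))$ is a $K$-point
of $\Gamma_b$. The fiber of $C_b$ over it is defined by
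$\gamma(b,b_j/q(x),Z)=0$. Hence this polynomial has no root in $K$.
\end{proof}

\subsection{Boundedness}
Propositions~\ref{prop:twist} and \ref{prop:comb} together give

\begin{corollary}\label{cor:bounded}
Let $U$ be a neighborhood of $0$ in $K^{m+1}$ and let $1\leq j\leq m$.
Then there is a neighborhood $V$ of $0$ in $K^m$ such that
$(b,b_j/q(x))\in U$ for all $b\in V$ and $x\in K$.
\end{corollary}

Addition need not be continuous for the product of the \'etale-open
topologies on $K$. This is why we have worked in every dimension: it
lets us pass to sums and products of values of $1/q$.

\begin{corollary}\label{cor:terms}
Let $\Phi\in K[t,y_1,\ldots,y_k]$ be divisible by $t$. Then there is a
neighborhood $V$ of $0$ in $K$ such that
\begin{equation}\label{eq:notone}
\Phi\bigl(\varepsilon,1/q(x_1),\ldots,1/q(x_k)\bigr)\neq1
\end{equation}
for all $\varepsilon\in V$ and all $x_1,\ldots,x_k\in K$.
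\end{corollary}

\begin{proof}
Choose monomials $\mu_1=1,\mu_2,\ldots,\mu_r$ in $y_1,\ldots,y_k$ which
include all those occurring in $\Phi$, and such that each $\mu_{m+1}$
is the product of a variable with some $\mu_{j(m)}$, $j(m)\leq m$. Since
$t$ divides $\Phi$, we can write $\Phi=\Psi(t\mu_1,\ldots,t\mu_r)$ with
a polynomial $\Psi$ that vanishes at $0$.

The set $U_r=\{b\in K^r\mid\Psi(b)\neq1\}$ is a neighborhood of $0$.
For $m=r-1,\ldots,1$ let $U_m$ be the neighborhood that
Corollary~\ref{cor:bounded} gives for $U_{m+1}$ and $j(m)$. Take
$\varepsilon\in V=U_1$ and substitute $y_i=1/q(x_i)$. By induction,
$(\varepsilon\mu_1,\ldots,\varepsilon\mu_m)\in U_m$ for all $m$. For
$m=r$ this is \eqref{eq:notone}.
\end{proof}

\section{Rational Points over $\bbZ_p$-Fields}
We first turn the bounded function into a valuation. Then we treat
Henselian fields.

\subsection{Proof of Theorem~\ref{thm:key}}
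The finite extensions of $K$ form a chain, and $X$ has a point over one
of them. By Fact~\ref{fact:down} we may replace $K$ by the largest one
over which $X$ has no point. Then we are in the situation of
Section~\ref{sec:bounded}.

Let $A$ be the subring of $K$ generated by the coefficients of $q$. For
each $\Phi\in tA[t,y_1,y_2,\ldots]$ consider the following first-order
condition on $\varepsilon$: it is nonzero, and \eqref{eq:notone} holds
for all $x_1,x_2,\ldots$. Any finitely many of these conditions can be
satisfied together in $K$, by Corollary~\ref{cor:terms} and because
neighborhoods of $0$ are infinite. By compactness, some element
$\varepsilon$ of an elementary extension $K^*$ of $K$ satisfies all of
them. Note that $K^*$ is a $\bbZ_p$-field in which $q$ has no root. Put
\[
R=A\bigl[\varepsilon,\ 1/q(x)\mid x\in K^*\bigr].
\]
The choice of $\varepsilon$ says that $1\notin\varepsilon R$. By
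Chevalley's extension theorem there is a valuation ring $\calO$ of
$K^*$ which contains $R$ and whose maximal ideal contains
$\varepsilon$. As $\varepsilon\neq0$, we have $\calO\neq K^*$.

For $x\in\calO$, both $q(x)$ and $1/q(x)$ lie in $\calO$. Hence the
monic polynomial $q\in\calO[x]$ has no root in the residue field, and
so it has no root in the Henselization $N$ of $(K^*,\calO)$. Thus $N$ is
Henselian and not separably closed. It is Galois over $K^*$, since
$\gal(K^*)$ is abelian. By Fact~\ref{fact:down}, $K^*$ is Henselian. By
Fact~\ref{fact:definable}, so is $K$. \qed

\subsection{Residue Characteristic Zero}
For a field of characteristic $0$ consider the property
\begin{equation}\tag{P}
\text{every smooth projective rationally connected variety has a
rational point.}
\end{equation}
Such varieties form an open subset of each Hilbert scheme over $\bbQ$.
Hence (P) is expressed by a set of first-order sentences, and it is
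preserved by elementary equivalence. Part (a) of the next lemma is the
argument of \cite{Kollar07,HX}.

\begin{lemma}\label{lem:puiseux}
Let $k$ be a field of characteristic $0$ with property \textup{(P)}.
\begin{enumerate}
\item $k$ is $C_1$.
\item The field $k\langle t\rangle=\bigcup_Nk(t^{1/N})^h$ of algebraic
Puiseux series has property \textup{(P)}. Here $h$ denotes the
Henselization at $t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P) and resolution of singularities, the special fiber in
Fact~\ref{fact:HX} has a $k$-point. A hypersurface of degree $d\leq n$
in $\bbP^n$ is a member of a pencil whose general member is smooth and
Fano, hence rationally connected. This proves (a).

Let $X$ be smooth, projective, and rationally connected over
$k\langle t\rangle$. After renaming $t$, we may assume that $X$ is
defined over $k(B)\subseteq k(t)^h$, where $B$ is a smooth curve and $t$
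is a local parameter at $c\in B(k)$. Choose a regular projective model
$\calX\to B$ of $X$ whose fiber over $c$ has strict normal crossings
support. Let $N$ be a common multiple of the multiplicities of this
fiber. Let $B'$ and $\calX'$ be the normalizations of $B$ and $\calX$
after adjoining $t^{1/N}$ to their function fields. The point of $B'$
over $c$ is rational, so the fiber of $\calX'$ over it has a $k$-point
$x'$. Let $x\in\calX(k)$ be its image.

There are regular parameters $z_1,\ldots,z_n$ and a unit $u$ at $x$ with
$t=uz_1^{m_1}\cdots z_r^{m_r}$ and all $m_i\geq1$. Let
$m=\gcd(m_1,\ldots,m_r)$. As $m\mid N$, the unit $u$ has an $m$th root in
$k(\calX')$. This root is regular at $x'$ by normality. Thus
$u(x)\in k^{\times m}$, and $u$ is an $m$th power in the Henselization
$\calO_{\calX,x}^h$. Multiplying $z_1,\ldots,z_r$ by suitable powers of
an $m$th root of $u$, we get
\[
\calO_{\calX,x}^h=k[z_1,\ldots,z_n]^h,\qquad
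t=z_1^{m_1}\cdots z_r^{m_r}.
\]
Send $z_i$ to $t^{1/(m_1+\cdots+m_r)}$ for $i\leq r$ and to $0$ for
$i>r$. This defines a point of $X$ over $k\langle t\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}(a)]
By Lemma~\ref{lem:puiseux}(a) it suffices to prove (P) for $K$. If $K$
is not Henselian, this is Theorem~\ref{thm:key}. So assume that $v_K$ is
nontrivial. Let $k$ be its residue field and $\Lambda$ its value group.

Suppose first that $k$ is not algebraically closed. By
Lemma~\ref{lem:unramified}, $\Lambda$ is divisible and $k$ is a
$\bbZ_p$-field. The field $k$ is not Henselian, since $v_K$ is the finest
Henselian valuation. So $k$ has (P) by Theorem~\ref{thm:key}. By the
Ax--Kochen--Ershov principle $K\equiv k\langle t\rangle$, and
Lemma~\ref{lem:puiseux}(b) applies.

Now suppose that $k$ is algebraically closed. Then $\gal(K)$ is the tame
inertia group. Hence $(\Lambda:p\Lambda)=p$, and $\Lambda$ is divisible
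by all other primes. Let $\Delta\neq0$ be a convex subgroup of
$\Lambda$. It is not divisible, for otherwise the corresponding proper
coarsening of $v_K$ would have an algebraically closed residue field. So
$\Delta$ maps onto $\Lambda/p\Lambda$, and $\Lambda/\Delta$ is
divisible. This means that $\Lambda$ is a regular ordered group
\cite{Conrad}. Dense regular groups with the same indices
$(\Lambda:n\Lambda)$ are elementarily equivalent \cite{RZ}. Therefore
$\Lambda\equiv\bbZ_{(p)}$, and
\[
K\equiv\bigcup_{p\nmid N}k((t^{1/N})).
\]
Each field $k((t^{1/N}))$ has (P), as a consequence of \cite{GHS}, see
\cite{CT11}, Th\'eor\`eme~7.5. Hence so does their union.
\end{proof}

\subsection{Algebraic Extensions of $\bbQ$}
Here the residue fields are algebraic over finite fields, and Euler
characteristics can replace Fact~\ref{fact:HX}. This idea comes from
\cite{ELW,Wittenberg}. We also use a theorem of Kuhlmann
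(\cite{Kuhlmann}, Theorem~1.4): a tame valued field is existentially
closed in a valued extension as soon as its value group and its residue
field are existentially closed in those of the extension.

\begin{lemma}\label{lem:euler}
Let $K$ be a $\bbZ_p$-field with a Henselian valuation of rank $1$ whose
residue field $k$ is PAC and not separably closed. Let $X$ be a
projective $K$-scheme with $p\nmid\chi(X,\calO_X)$. Then
$X(K)\neq\emptyset$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unramified}, $K$ is tame, its value group is
divisible, and $k$ is a $\bbZ_p$-field. Let $k_1/k$ be the extension of
degree $p$. Let $\calO$ be the valuation ring and $\pi\neq0$ an element
of its maximal ideal. A model of $X$ is a flat projective
$\calO$-scheme with generic fiber $X$. Models are finitely presented and
form an inverse system.

For a model $\calX$, let $\Sigma(\calX)$ be the set of points of
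$\calX_k$ whose residue field contains no copy of $k_1$. This set is
nonempty. Otherwise the normalization of every integral closed
subscheme of $\calX_k$ would be a $k_1$-scheme. By d\'evissage, $p$ would
then divide the Euler characteristic of every coherent sheaf on
$\calX_k$, whereas $\chi(\calX_k,\calO_{\calX_k})=\chi(X,\calO_X)$.

If the residue field of a point contains $k_1$, then the same is true on
a dense open subset of its closure. So $\Sigma(\calX)$ is closed, and
hence compact, in the constructible topology. The transition maps
respect these sets. Thus there is a compatible family of points
$\xi_\calX\in\Sigma(\calX)$. Let $A$ be the direct limit of their local
rings. It is a local ring, flat over $\calO$, whose residue field
$\kappa$ does not contain $k_1$.

A finitely generated ideal of $A$ which contains a power of $\pi$ is
principal, since we may blow it up on a model. Let
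$J=\bigcap_n\pi^nA$. If $a\notin\pi^nA$, then the principal ideal
$(a,\pi^n)$ must be generated by $a$. So the elements outside $J$ are
exactly those that divide a power of $\pi$. They are closed under
multiplication, and of any two of them one divides the other. Hence
$A/J$ is a valuation ring which dominates $\calO$ and has residue field
$\kappa$. Over its fraction field $K'$ the scheme $X$ has a point.

Since $k_1\not\subseteq\kappa$, the extension $\kappa/k$ is regular. So
the PAC field $k$ is existentially closed in $\kappa$ (\cite{FJ},
Proposition~11.3.5). A nonzero divisible ordered abelian group is
existentially closed in every extension. By Kuhlmann's theorem $K$ is
existentially closed in $K'$, and therefore $X(K)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}(b)]
If $K$ is not Henselian, apply (a). Otherwise $K$ has a Henselian
valuation of rank $1$ whose residue field $k$ is algebraic over some
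$\bbF_\ell$. If $k$ is algebraically closed, then $K$ is algebraic over
the strict Henselization of $\bbQ$ at $\ell$, so it is $C_1$ by Lang's
theorem (\cite{Lang}; \cite{Serre}, II.3.3). If not, then $k$ is a
$\bbZ_p$-field. Hence it is infinite, and so it is PAC (\cite{FJ},
Corollary~11.2.4). A hypersurface of degree $d\leq n$ in $\bbP^n$ has
$\chi(\calO)=1$, so Lemma~\ref{lem:euler} applies.
\end{proof}

\section{Zero-Cycles over Procyclic Fields}
It remains to put the primes together. Let $K$ be a procyclic field, and
let $K_p$ be the fixed field of the Sylow $p$-subgroup of $\gal(K)$. The
field $K$ is not formally real: a real closure would be Galois over $K$
and without automorphisms, hence equal to $K$. So $\gal(K)$ is
torsion-free, and $K_p$ is either $\tilde K$ or a $\bbZ_p$-field.

A point of a $K$-variety over $K_p$ is a closed point of degree prime to
$p$. Thus a variety which has a point over every $K_p$ has a zero-cycle
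of degree $1$. We may ignore the primes with $K_p=\tilde K$.

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:algebraic}}
If $K$ has residue characteristic $0$, then so do the fields $K_p$, by
Corollary~\ref{cor:reschar}. Hence Theorem~\ref{thm:points}(a) applies
to them. If $K=\tilde\bbQ(\sigma)$ and $\sigma$ is not of order $2$, then
$K$ is procyclic and Theorem~\ref{thm:points}(b) applies to the fields
$K_p$. In both cases the finite extensions of $K$ satisfy the same
hypothesis as $K$, so $K$ is $C_1^0$. \qed

\subsection{Proof of Theorem~\ref{thm:large}}
Restricting to a linear subspace, we may assume that $n=d$. The
hypersurface has a zero-cycle of degree $d$, so only the primes
$p\mid d$ matter. Fix one of them. By Corollary~\ref{cor:reschar} and
Theorem~\ref{thm:points}(a), it suffices to bound the residue
characteristics of those $\bbZ_p$-fields over which some form of degree
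$d$ in $d+1$ variables has no nontrivial zero.

Suppose that there is a sequence of such fields with residue
characteristics tending to infinity. A nonprincipal ultraproduct of them
is a $\bbZ_p$-field which is not $C_1$. By Fact~\ref{fact:definable} its
residue characteristic is $0$. This contradicts
Theorem~\ref{thm:points}(a). \qed

\subsection{Non-Henselian Fields}
If $K$ is not Henselian, then by Fact~\ref{fact:down} neither is any
$K_p\neq\tilde K$. So Theorem~\ref{thm:key} gives the following result in
every characteristic.

\begin{corollary}
Over a procyclic field which is not Henselian, every smooth projective
separably rationally connected variety has a zero-cycle of degree $1$.
\end{corollary}

\end{document}
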